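# The Steiner ratio of Hilbert space and optimal planar shallow-light trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine two extremal constants of Euclidean network design. First, the Steiner ratio of Hilbert space is exactly $\sqrt3/(4-\sqrt2)=0.6698\ldots$, so the 1976 construction of Chung and Gilbert is asymptotically optimal among all point sets in all dimensions. Second, the worst-case lightness of planar spanning trees with root stretch $1+\varepsilon$ is $\big(\frac{2\pi}{2\pi+1}+o(1)\big)/\varepsilon$. This gives the sharp asymptotic answer to a question of Khuller, Raghavachari and Young. The first result also yields shallow-light trees of lightness $(1.4929\ldots+o(1))/\varepsilon$ in every dimension.

## 1. Introduction

For a finite set $P$ in a Euclidean space, $\mathrm{mst}(P)$ is the length of a minimum spanning tree. We write $\mathrm{smt}(P)$ for the length of a shortest tree that contains $P$ and may use additional vertices.

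**Shallow-light trees.** A spanning tree of a finite set $S\subset\mathbb R^d$ with root $s\in S$ is *$(1+\varepsilon)$-shallow* if the tree path from $s$ to each $p\in S$ has length at most $(1+\varepsilon)|p-s|$. Its *lightness* is its length divided by $\mathrm{mst}(S)$. Let $\Lambda_d(\varepsilon)$ be the supremum, over $S$ and $s$, of the least lightness of such a tree.

Khuller, Raghavachari and Young [10] proved the upper bound $1+2/\varepsilon$, showed that it is tight for graphs, and asked whether the Euclidean plane allows better. An example of Elkin and Solomon [5] gives $\Lambda_2(\varepsilon)\ge\big(\frac{2\pi}{2\pi+1}-o(1)\big)/\varepsilon$. Recently Le, Solomon, Than, Tóth and Zhang [12] lowered the leading constant from $2$ to $0.9875\ldots$ in the plane and to $5/3$ in every dimension. They also proved a lower bound of $4/3$ in high dimension, and left the planar gap as an open problem.

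**The Steiner ratio.** Let $\rho_d=\inf \mathrm{smt}(P)/\mathrm{mst}(P)$ over finite $P\subset\mathbb R^d$ with $|P|\ge2$. The Steiner ratio of Hilbert space is $\rho_\infty=\lim_d\rho_d$. The problem of determining these ratios goes back to Gilbert and Pollak [7]. Graham and Hwang [8] proved $\rho_\infty\ge1/\sqrt3$. This was raised to $0.615$ by Du [3] and later to $0.62$ [4]. Chung and Gilbert [2] used regular simplices to show that $\rho_\infty$ is at most
$$\rho:=\frac{\sqrt3}{4-\sqrt2}=0.6698\ldots$$

### Results

**Theorem 1.** Every finite subset $P$ of a Hilbert space satisfies $\mathrm{smt}(P)\ge\rho\cdot\mathrm{mst}(P)$. Moreover $\rho\le\rho_d\le(1+2/d)\rho$, so $\rho_\infty=\rho$.

**Theorem 2.** As $\varepsilon\to0$,
$$\Lambda_2(\varepsilon)=\frac{2\pi}{2\pi+1}\cdot\frac1\varepsilon+O(\varepsilon^{-10/11}).$$

**Theorem 3.** Uniformly in $d$, $\ \Lambda_d(\varepsilon)\le\dfrac1{\rho\,\varepsilon}+O(\varepsilon^{-1/2})$.

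| Quantity | Previously | This paper |
|---|---|---|
| Steiner ratio of Hilbert space | $[0.62,\ 0.6698\ldots]$ | exactly $0.6698\ldots$ |
| Lightness constant, plane | $[0.8626\ldots,\ 0.9875\ldots]$ | exactly $0.8626\ldots$ |
| Lightness constant, unbounded dimension | $[4/3,\ 5/3]$ | at most $1.4929\ldots$ |

We also find that the unit regular simplex with $n$ vertices has $\mathrm{smt}=\rho n+O(1)$. It therefore minimizes $\mathrm{smt}/\mathrm{mst}$ among $n$-point sets up to a factor $1+O(1/n)$. This is an asymptotic form of the "simplex is the best" conjecture of [6]. We do not determine $\rho_d$ for fixed $d\ge 2$, or the lightness constant for $d\ge3$.

### Tools and credit

We use three classical facts.

- **Kirszbraun's theorem [11].** A Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same Lipschitz constant.
- **Kruskal's formula.** $\mathrm{mst}(P)=\int_0^\infty(k(t)-1)\,dt$, where $k(t)$ counts the components of the graph joining points of $P$ at distance at most $t$.
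- **Structure of shortest trees [7].** A shortest tree containing $P$ exists. It can be chosen so that every vertex outside $P$ has three edges meeting at $120^\circ$.

Kirszbraun's theorem was applied to Steiner trees in [9]. The use of cones, annuli, buffers and radial paths in Section 5 follows [12], and the random shift is in the style of Arora [1].

## 2. The Steiner ratio of Hilbert space

Fix a tree containing $P$, where $|P|\ge2$, and call the points of $P$ *terminals*. By pruning, shortcutting and inserting edges of length zero, we may assume that the terminals are exactly the leaves and that all other nodes have degree three.

Root the tree at a terminal $o$, let $v_0$ be its neighbour, and put $N=P\setminus\{o\}$. For a node $v\ne o$, let $v^+$ be its parent and $N_v\subseteq N$ the set of leaves in its subtree. In this section $\theta=1-1/\sqrt2$.

The proof has two parts. We first construct flows that depend only on the topology of the tree and bound its length from below. We then map $P$ to a configuration on which this bound can be evaluated.

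### 2.1 Flows on a binary tree

Define $\omega_v\in\mathbb R^N$ by $\omega_v(i)=2^{-k/2}$ if $i\in N_v$ lies $k$ edges below $v$, and $\omega_v(i)=0$ otherwise. If $v$ has children $l,r$, then $\omega_v=(\omega_l+\omega_r)/\sqrt2$. Hence every $\omega_v$ is a unit vector.

Define an $N\times N$ matrix $M$ by $M_{ii}=1$ and
$$M_{ij}=-\theta\,\omega_l(i)\,\omega_r(j)^2\qquad(i\ne j).$$
Here $l,r$ are the children of the lowest common ancestor of $i$ and $j$, labelled so that $i\in N_l$ and $j\in N_r$.

**Lemma 4.** Assign to each node $v$ a point $z_v$ of a Hilbert space, with $z_o=0$. For all orthonormal vectors $(q_i)_{i\in N}$,
$$\sum_{i,j\in N}M_{ij}\langle q_i,z_j\rangle\le\frac1{\sqrt2\,\rho}\sum_{v\ne o}|z_v-z_{v^+}|.$$

*Proof.* For each $i\in N$, send one unit of flow upward from $i$ by the following rules.

- When upward flow reaches an internal node, a fraction $1/\sqrt2$ continues upward and the remaining fraction $\theta$ turns down to the other child.
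- Downward flow splits equally at each internal node.

Each leaf $j\in N\setminus\{i\}$ receives $-M_{ij}$, and the rest arrives at $o$. Let $f_i(v)$ be the signed flow from $v$ to $v^+$. Flow conservation and $z_o=0$ give
$$\sum_jM_{ij}z_j=\sum_{v\ne o}f_i(v)(z_v-z_{v^+}).\tag{1}$$

For $i\in N_v$ we have $f_i(v)=\omega_v(i)$, so $\sum_{i\in N_v}f_i(v)^2=1$. Put $D_v=\sum_{i\notin N_v}f_i(v)^2$. Then $D_{v_0}=0$, and $D_l=\theta^2+D_v/4$ whenever $l$ is a child of an internal node $v$. Thus $D_v\le4\theta^2/3$ for all $v$, and
$$\Big|\sum_if_i(v)q_i\Big|^2=1+D_v\le1+\frac{4\theta^2}3=\frac{9-4\sqrt2}3=\frac1{2\rho^2}.$$
Take the inner product of (1) with $q_i$, sum over $i$, and apply Cauchy–Schwarz on each edge. ∎

For nonempty $C\subseteq N$, let $\mathbf 1_C$ be its indicator vector. Let $\alpha_C$ be the unit vector obtained by setting the coordinates of $\omega_{v_0}$ outside $C$ to zero and normalizing.

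**Lemma 5.** $\langle\alpha_C,M\mathbf 1_C\rangle\ge1$ for every nonempty $C\subseteq N$.

*Proof.* Put
$$m_v=\sum_{i\in C}\omega_v(i)^2\in[0,1],\qquad F_v=\sum_{i,j\in C\cap N_v}\omega_v(i)M_{ij}.$$
We show by induction that $F_v\ge\sqrt{m_v}$. The case $v=v_0$ is the lemma.

At a leaf, both sides are $0$ or both are $1$. If $v$ has children $l,r$, then
$$2m_v=m_l+m_r,\qquad\sqrt2\,F_v=F_l+F_r-2\theta\,m_lm_r.$$
Let $a\le b$ be the numbers $\sqrt{m_l},\sqrt{m_r}$. The expression $a+b-\sqrt{a^2+b^2}$ is nondecreasing in $b$, so it is at least $(2-\sqrt2)a=2\theta a\ge2\theta a^2b^2$. Therefore
$$\sqrt2F_v\ge a+b-2\theta a^2b^2\ge\sqrt{a^2+b^2}=\sqrt{2m_v}.\qquad∎$$

### 2.2 The lower bound in Theorem 1

For $t\ge0$, join the terminals at distance at most $t$. Let $\Pi_t$ be the set of components that do not contain $o$. Kruskal's formula reads $\mathrm{mst}(P)=\int_0^\infty|\Pi_t|\,dt$.

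Call $C$ a *cluster* if it belongs to some $\Pi_t$. It does so for $t$ in a bounded interval $[b_C,d_C)$. Put $w_C=\sqrt{d_C^2-b_C^2}$, and take orthonormal vectors $e_C$, one for each cluster.

**Step 1: move the terminals.** For $i\in P$ define
$$z_i=\sum_{C\ni i}w_Ce_C.$$
In particular $z_o=0$. The clusters that contain $i$ but not $j$ have disjoint intervals $[b_C,d_C)$ inside $[0,|i-j|]$. Hence $|z_i-z_j|^2\le2|i-j|^2$.

By Kirszbraun's theorem, $i\mapsto z_i$ extends to a $\sqrt2$-Lipschitz map. This defines $z_v$ for the internal nodes. If the original tree has length $\ell$, Lemma 4 gives
$$\sum_{i,j}M_{ij}\langle q_i,z_j\rangle\le\ell/\rho\tag{2}$$
for all orthonormal $(q_i)$. It remains to choose them so that the left side is at least $\mathrm{mst}(P)$.

**Step 2: choose the vectors.** Let
$$E_t=\sum_{C\in\Pi_t}\alpha_C\alpha_C^{\mathsf T}.$$
This is an orthogonal projection of rank $|\Pi_t|$. It equals $I$ for small $t$ and $0$ for large $t$.

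For $t<t'$, each member of $\Pi_{t'}$ is a union of members of $\Pi_t$. All the $\alpha_C$ are normalized restrictions of one vector, so the ranges of the $E_t$ decrease with $t$. Thus $\mathbb R^N$ has an orthonormal basis in which each basis vector is fixed by $E_t$ before some time $r>0$ and is annihilated afterwards.

The matrix $W=\int_0^\infty E_t\,dt$ has eigenvalue $r$ on such a vector. It follows that
$$\operatorname{tr}W=\mathrm{mst}(P),\qquad W^2=\int_0^\infty2tE_t\,dt=\sum_Cw_C^2\,\alpha_C\alpha_C^{\mathsf T},\qquad W^{-1}=\int_0^\infty(I-E_t)\frac{dt}{t^2}.$$
Define
$$q_i=\sum_Cw_C\,(W^{-1}\alpha_C)_i\;e_C.$$
The Gram matrix of these vectors is $W^{-1}W^2W^{-1}=I$, so they are orthonormal. Also
$$\sum_{i,j}M_{ij}\langle q_i,z_j\rangle=\sum_Cw_C^2\,\langle W^{-1}\alpha_C,M\mathbf 1_C\rangle.\tag{3}$$

**Step 3: use the signs.** Fix a cluster $C$ and a time $t$, and let $u=(I-E_t)\alpha_C$. We claim that, for some $a\ge0$, the vector $u$ equals $a\,\alpha_C$ on $C$ and is nonpositive off $C$. There are three cases.

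- If $C$ is a union of members of $\Pi_t$, then $u=0$.
- If $C$ lies in the component of $o$, then $u=\alpha_C$.
- Otherwise $C\subset C'\in\Pi_t$, and $u=\alpha_C-\lambda\alpha_{C'}$ with $\lambda=\langle\alpha_C,\alpha_{C'}\rangle\in[0,1]$. Since $\alpha_{C'}$ equals $\lambda\alpha_C$ on $C$, we can take $a=1-\lambda^2$.

The vector $M\mathbf 1_C$ is also nonpositive off $C$. By Lemma 5,
$$\langle u,M\mathbf 1_C\rangle\ge a\langle\alpha_C,M\mathbf 1_C\rangle\ge a=\langle u,\alpha_C\rangle.$$
Integrating against $dt/t^2$ gives $\langle W^{-1}\alpha_C,M\mathbf 1_C\rangle\ge\langle W^{-1}\alpha_C,\alpha_C\rangle$. So (3) is at least
$$\sum_Cw_C^2\langle W^{-1}\alpha_C,\alpha_C\rangle=\operatorname{tr}(W^{-1}W^2)=\mathrm{mst}(P).$$
Together with (2), this proves $\ell\ge\rho\cdot\mathrm{mst}(P)$.

### 2.3 Sharpness

For completeness we give a version of the Chung–Gilbert construction. Let $n=2^k$. Take the points $e_i/\sqrt2\in\mathbb R^n$, which form a unit regular simplex, as the leaves of a complete binary tree.

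Let $c_v$ be the centroid of the leaves below $v$. Place the top node and the leaves at $x_v=c_v$. Place every other node at $x_v=c_v+(x_{v^+}-c_v)/\sqrt2$.

Suppose $v$ has height $j<k$. The vector $c_{v^+}-c_v$ has squared length $2^{-j}/4$, has coordinate sum zero, and is supported on the leaves below $v^+$. The vector $x_{v^+}-c_{v^+}$ is constant on those coordinates, so the two are orthogonal. Downward induction gives
$$|x_{v^+}-c_v|^2\le\tfrac12\cdot\tfrac{2^{-j-1}}3+\tfrac{2^{-j}}4=\tfrac{2^{-j}}3.$$
The length of the tree is therefore at most
$$\frac n{\sqrt3}\Big(1+\theta\sum_{j\ge1}2^{-3j/2}\Big)=\rho n,$$
whereas $\mathrm{mst}=n-1$. The largest power of two $n\le d+1$ has $n-1\ge d/2$, so $\rho_d\le(1+2/d)\rho$. This proves Theorem 1. ∎

For general $n$, split the vertices into groups whose sizes are distinct powers of two. Joining the centroids of the groups to the origin costs $O(1)$. Hence the unit regular simplex with $n$ vertices has $\mathrm{smt}=\rho n+O(1)$.

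## 3. Shallow-light trees in every dimension

From now on the root $s$ is the origin, $T$ is a minimum spanning tree of $S$, and $w$ is its length. It suffices to construct a light *graph* on $S$ with the required root distances, since its shortest-path tree is no heavier.

**Lemma 6.** For $0<\gamma<1$ there is a set $Z\subseteq S\setminus\{s\}$ such that:

1. $\sum_{z\in Z}|z|\le2w/\gamma$;
2. every $p\in S\setminus\{s\}$ has some $z\in Z$ with $|z|\le|p|$ and $\operatorname{dist}_T(z,p)\le\gamma|p|$.

*Proof.* Scan $S\setminus\{s\}$ by nondecreasing norm. Add $p$ to $Z$ unless a point already in $Z$ is within tree distance $\gamma|p|$. This ensures (2).

Distinct $z,z'\in Z$ have tree distance greater than $\gamma\max(|z|,|z'|)$. So the initial pieces of length $\gamma|z|/2$ of the tree paths from $z$ to $s$ are disjoint. This gives (1). ∎

*Proof of Theorem 3.* Take $\gamma=\varepsilon^{3/2}$ and $\delta=\varepsilon-\gamma$. Start with $T$ and scan $Z$ by nondecreasing norm. If an earlier *hub* lies within distance $\delta|z|$ of $z$, join $z$ to it. Otherwise make $z$ a hub and join it to $s$.

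Each $z\in Z$ now has root distance at most $(1+\delta)|z|$. Hence each $p\in S$ has root distance at most $(1+\varepsilon)|p|$.

The edges added for non-hubs cost at most $2\delta w/\gamma=O(w/\sqrt\varepsilon)$. Let $A$ consist of $s$ and the hubs. Each hub $h$ is at distance at least $\delta|h|$ from all other points of $A$. Root a minimum spanning tree of $A$ at $s$ and charge each hub to its parent edge. By Theorem 1,
$$\delta\sum_h|h|\le\mathrm{mst}(A)\le\mathrm{smt}(A)/\rho\le w/\rho.$$
The total length is at most $w/(\rho\delta)+O(w/\sqrt\varepsilon)=w/(\rho\varepsilon)+O(w/\sqrt\varepsilon)$. ∎

## 4. A planar Steiner inequality

In the extremal circle example, the minimum spanning tree pays separately for reaching the circle and for going around it. For Theorem 2 we must show that these two costs essentially add on every instance. This section proves the required inequality. In the application, $x$ will be a scaled angle and $y$ a scaled logarithm of the radius.

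Call $y(p)$ the *height* of $p\in\mathbb R^2$. Call $p,q$ *independent* if
$$|p-q|\ge1+|y(p)-y(q)|,\quad\text{equivalently}\quad|x(p)-x(q)|\ge\sqrt{1+2|y(p)-y(q)|}.$$
A finite set is independent if its points are pairwise independent. Fix the constants
$$\sigma=\frac{\sqrt3}2,\qquad\kappa=\frac1{2\pi},\qquad R=29,\qquad c=\frac{1.06}{29},\qquad c'=1-\sigma-c>0.$$
They satisfy
$$cR=1.06<\kappa\big(\sqrt{1+2R}-1\big)=1.063\ldots,\tag{4}$$
$$1+c'R=3.825\ldots<\tfrac12\sqrt{1+2R}=3.840\ldots\tag{5}$$

List a nonempty independent set $P$ from left to right as $p_1,\dots,p_n$. Write
$$t_i=x(p_{i+1})-x(p_i),\qquad\Delta_i=y(p_{i+1})-y(p_i),\qquad D_i=|\Delta_i|,$$
so that $t_i\ge\sqrt{1+2D_i}$. Let $I(P)$ be the smallest interval containing the heights, and let
$$U(P)=\bigcup_{p\in P}\,[\,y(p)-R/2,\ y(p)+R/2\,].$$
For subsets of $\mathbb R$, $|\cdot|$ denotes Lebesgue measure. Adding the intervals one at a time shows that
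$$|U(P)|\le R+\sum_i\min(D_i,R).\tag{6}$$
A *gap* of $P$ is an open subinterval of $I(P)$, of length greater than $R$, that contains no height of $P$.

**Lemma 7.** If $P$ is independent and has no gap, then $\mathrm{smt}(P)\ge n-1+(1-c)|I(P)|$.

*Proof.* Let $K$ be a shortest tree for $P$. Let $p_a$ be a lowest point and $p_b$ a highest point of $P$. After a reflection we may assume $a\le b$.

Strip $i$ is the open vertical strip between $p_i$ and $p_{i+1}$. Call it *thin* if some vertical line in it avoids the vertices of $K$ and meets exactly one edge. Such an edge separates $p_1,\dots,p_i$ from $p_{i+1},\dots,p_n$ in $K$. Set
$$\beta_i=\begin{cases}0&\text{if }i\notin[a,b),\\ \sigma&\text{if }i\in[a,b)\text{ and strip }i\text{ is not thin},\\ \min\big(\sigma,\frac{D_i}{1+D_i}\big)&\text{if }i\in[a,b)\text{ and strip }i\text{ is thin}.\end{cases}$$
For each $i$, send $\beta_i$ units of flow through $K$ from $p_i$ to $p_{i+1}$. Orient the edges arbitrarily, and let $f_e$ be the net flow on $e$.

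*We claim that $|f_e|\le\sigma$.* Write $\beta_i=\int_0^\sigma\mathbf 1[\beta_i>\tau]\,d\tau$ and fix $\tau\in(0,\sigma)$. Over a maximal run of consecutive indices with $\beta_i>\tau$, the unit flows add up to a unit flow along one path of $K$. Different runs are separated by a thin strip, so their paths are edge-disjoint. Integrating over $\tau$ proves the claim.

Every edge satisfies $|e|\ge f_e\,\Delta y(e)+\sqrt{1-f_e^2}\,|\Delta x(e)|$. The first terms sum to $\sum_i\beta_i\Delta_i$.

To sum the second terms, consider a vertical line in strip $i$ that avoids the vertices. If it meets only one edge, that edge has $|f_e|=\beta_i$. Otherwise it meets at least two edges, each with $\sqrt{1-f_e^2}\ge1/2$. Integrating over $x$ and using $|I(P)|=\sum_{a\le i<b}\Delta_i$, we get
$$\operatorname{len}(K)\ge\sigma|I(P)|+\sum_ig_i,$$
where $g_i=t_i\sqrt{1-\beta_i^2}-(\sigma-\beta_i)\Delta_i$ for thin strips with $i\in[a,b)$, and $g_i=t_i$ for all other strips.

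*We claim that $g_i\ge1+c'\min(D_i,R)$.* There are three cases.

- If $g_i=t_i$, this follows from (5), since $\sqrt{1+2D}$ is concave and increasing.
- If strip $i\in[a,b)$ is thin and $D_i\le D_*:=\sigma/(1-\sigma)$, then
$$g_i\ge\frac{1+2D_i}{1+D_i}+\frac{D_i^2}{1+D_i}-\sigma D_i=1+(1-\sigma)D_i.$$
- If strip $i\in[a,b)$ is thin and $D_i>D_*$, then $g_i\ge\frac12\sqrt{1+2D_i}$. This concave increasing function equals $1+(1-\sigma)D_*$ at $D_*$, and it exceeds $1+c'R$ at $R$ by (5).

Since $P$ has no gap, $|U(P)|=R+|I(P)|$. So (6) gives $\sum_i\min(D_i,R)\ge|I(P)|$. Thus $\operatorname{len}(K)\ge n-1+(\sigma+c')|I(P)|$, as required. ∎

**Proposition 8.** Let $U\subseteq\mathbb R$ be measurable, and define the measure $\mu(A)=|A|-c|A\cap U|$. Every nonempty independent set $P$ with $U(P)\subseteq U$ satisfies
$$\mathrm{smt}(P)\ge|P|-1+\mu(I(P)).$$

*Proof.* Take a counterexample $P$ of least size $n$, and a shortest tree $K$ for it. If $P$ had no gap, then $I(P)\subseteq U$ and Lemma 7 would give the inequality. So $P$ has a gap.

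Every terminal is a leaf of $K$. Otherwise we could split $K$ at a terminal and add the inequalities for the two smaller terminal sets.

Call the path in $K$ from a lowest terminal $p^-$ to a highest terminal $p^+$ the *trunk*. A *branch* is an edge off the trunk together with everything beyond it. A branch with $m$ terminals has length less than $m$, since otherwise deleting it would leave a smaller counterexample.

A *cherry* is a branch with two terminals. It consists of a stem and two legs. Each leg is itself a branch, so it is shorter than $1$. By independence the legs have total length at least $1$, so the stem is also shorter than $1$.

Call an edge *steep* if it makes an angle greater than $60^\circ$ with the horizontal. At most one edge at each vertex is steep. Since $(1+l/2)^2\le1+\sqrt3\,l$ for $l\in[0,1]$, independence implies:

$(*)$ No two terminals satisfy $|\Delta x|<1+l/2$ and $|\Delta y|\ge\sigma l$ with $l\in[0,1]$.

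**Step 1: the stem of a cherry is steep.** Suppose not. After reflections, the stem leaves the branching point at an angle in $[0^\circ,60^\circ]$. The legs then leave at angles in $[120^\circ,180^\circ]$ and $[240^\circ,300^\circ]$. Their endpoints violate $(*)$, with $l$ the length of the second leg.

**Step 2: every branch is a single edge or a cherry.** Otherwise take a minimal branch with at least three terminals. Its first edge ends at a vertex $v$ from which two smaller branches hang. At least one of them is a cherry. They are not both cherries, since only one edge at $v$ can be steep. So one is a cherry with a steep stem $vu$, and the other is a single edge $vr$.

Reflect so that $v$ is above $u$. Then $vr$ goes upward from $v$. The two legs go downward from $u$, one to the left and one to the right. Let $q$ be the end of the leg that points to the same side as $vr$. The horizontal displacements of $uq$ and $vr$ have the same sign and are less than $1$ in absolute value. Hence $q$ and $r$ violate $(*)$ with $l=|uv|$.

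**Step 3: cut at the gap.** For an interior trunk vertex $a$, let $q(a)$ be the nearest terminal in the branch attached at $a$. Put $q(p^\pm)=p^\pm$. Then $|a-q(a)|<3/2$, because a cherry has length less than $2$ and its longer leg has length at least $1/2$.

Walking from $p^-$ to $p^+$, we find a trunk edge $ab$ with $q(a)$ below the gap and $q(b)$ above it. Let $J$ be the interval between their heights, and let $D=|J|>R$. A piece of length $R/2$ at each end of $J$ lies in $U$, so $\mu(J)\le D-1.06$.

Deleting $ab$ splits $P$ into sets $P_1\supseteq\{p^-,q(a)\}$ and $P_2\supseteq\{q(b),p^+\}$. Thus $I(P)\subseteq I(P_1)\cup J\cup I(P_2)$. By minimality,
$$\operatorname{len}(K)\ge|ab|+n-2+\mu(I(P))-(D-1.06).$$
We reach a contradiction once we show $|ab|\ge D-0.06$.

If $ab$ is not steep, then $|ab|\ge(D-3)/\sigma\ge D$, because $D>29$.

If $ab$ is steep, then by Step 1 no cherry is attached at $a$ or $b$. So each of $q(a)-a$ and $q(b)-b$ is either zero, or has length less than $1$ and makes an angle of $60^\circ$ with the line $ab$. By independence,
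$$(1+D)^2\le|q(a)-q(b)|^2\le(|ab|+1)^2+3.$$
For $D\ge29$ we have $(D+0.94)^2+3<(1+D)^2$. Hence $|ab|>D-0.06$. ∎

**Corollary 9.** Let $K$ be a finite forest with $k$ components, drawn in the plane with rectifiable arcs. Let $P\subseteq K$ be an independent set lying in a vertical strip of width $X$. Then
$$(1+\kappa)|P|\le\kappa X+\operatorname{len}(K)-|y(K)|+8k.$$

*Proof.* Since $\operatorname{len}(K)\ge|y(K)|$, we may assume $P\ne\emptyset$. Define $\mu$ using $U=U(P)$.

Consider a component $K_j$, and put $P_j=P\cap K_j$. Attach a segment with displacement $(2\sqrt Y,Y)$ at a highest point of $K_j$, and one with the opposite displacement at a lowest point. Each has length at most $Y+2$. For large $Y$, the two new endpoints and $P_j$ form an independent set $P_j'$.

The set $U(P_j')\cap I(P_j')$ is covered by $U(P)\cap y(K_j)$ and four intervals of length $R/2$. Proposition 8, applied to $P_j'$ and the set $U(P_j')$, therefore gives
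$$\operatorname{len}(K_j)+2Y+4\ge|P_j|+1+\mu(y(K_j))+2Y-2cR.$$
Thus $\operatorname{len}(K_j)\ge|P_j|+\mu(y(K_j))-6$. Summing over $j$,
$$\operatorname{len}(K)\ge|P|+|y(K)|-c|U(P)|-6k.$$
By (4) and concavity, $c\min(D_i,R)\le\kappa(\sqrt{1+2D_i}-1)\le\kappa(t_i-1)$. So (6) gives
$$c|U(P)|\le1.06+\kappa(X-|P|+1).$$
Since $1.06+\kappa\le2k$, the corollary follows. ∎

## 5. Proof of Theorem 2

**Lower bound (Elkin and Solomon).** Place $n=2\pi/\varepsilon-O(1)$ equally spaced points on the unit circle around $s$, at mutual distances greater than $\varepsilon$. A $(1+\varepsilon)$-shallow tree must join each of them directly to $s$. The minimum spanning tree has length at most $2\pi+1$, so $\Lambda_2(\varepsilon)\ge n/(2\pi+1)$.

For the upper bound, let $\varepsilon$ be small and set
$$\eta=\varepsilon^{1/11},\qquad\gamma=\eta\varepsilon,\qquad\delta=\varepsilon-2\gamma,\qquad\alpha=\eta^2,\qquad\varphi=\frac{2\pi}{\lceil2\pi\eta/\varepsilon\rceil}.$$
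Then $\varepsilon/(2\eta)\le\varphi\le\varepsilon/\eta$. Take $Z$ from Lemma 6, and let $L=\max_{p\in S}|p|\le w$. We regard $T$ as a union of segments.

### 5.1 A polar grid

Divide the plane into cones of angle $\varphi$ with apex $s$, with a uniformly random rotation. Cut the cones by the circles of radii $e^{\alpha(j+u)}$, $j\in\mathbb Z$, where $u$ is uniform in $[0,1)$. The resulting closed regions are the *cells*.

Call $z\in Z$ *exceptional* if $\ln|z|$ is within $\eta^4$ of some $\alpha(j+u)$. This has probability $2\eta^2$, so the expected sum of $|z|$ over exceptional points is at most $4\eta w/\varepsilon$.

Let $V$ be the set of points other than $s$ where $T$ meets a grid ray or a grid circle. In polar coordinates $(r,\vartheta)$,
$$\mathbb E\sum_{p\in V}|p|\le\frac1\varphi\int_Tr\,|d\vartheta|+\frac1\alpha\int_T|dr|\le\frac w\varphi+\frac w\alpha=O(\eta w/\varepsilon).$$
We may therefore fix a grid that avoids $S\setminus\{s\}$ and satisfies
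$$\sum_{z\text{ exceptional}}|z|+\sum_{p\in V}|p|=O(\eta w/\varepsilon).\tag{7}$$

In each cell use the coordinates $(x,y)=(\vartheta,\ln r)/\delta$. The cell becomes a rectangle of width $\varphi/\delta$. If $d\ell$ is the length element in these coordinates, then the Euclidean length element is $\delta r\,d\ell$, and $dr=\delta r\,dy$.

### 5.2 The graph

Start with $T$ and add three kinds of edges.

1. Join each exceptional point to $s$.
2. In each cell, scan the non-exceptional points of $Z$ by nondecreasing norm. Make $z$ a *hub* if, in the coordinates of the cell, it is independent of all earlier hubs of that cell. Otherwise join $z$ to an earlier hub $h$ of which it is not independent.
3. For each cone and each $k\ge1$, take the $k$-th hub of every cell of the cone that has at least $k$ hubs. Add a *radial path* from $s$ through these hubs in order of increasing norm.

### 5.3 Stretch

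Let $p,q$ be consecutive hubs on a radial path, and let $g=\ln(|q|/|p|)$. A grid circle separates them and neither is exceptional, so $g\ge2\eta^4$. Also
$$(|q|-|p|)^2=4|p||q|\sinh^2(g/2)\ge|p||q|g^2.$$
Since $\varphi^2/g^2\le\varepsilon^2/\eta^{10}=\gamma$, we get
$$|q-p|^2\le(|q|-|p|)^2+|p||q|\varphi^2\le(1+\gamma)(|q|-|p|)^2.$$
Hence a radial path reaches each of its hubs $h$ within length $(1+\gamma)|h|$.

Now let $hz$ be an edge of the second kind. Follow the curve from $h$ to $z$ that is straight in the coordinates of the cell. Along it $r\le|z|$. Also $\int(d\ell-dy)<1$, because $|h|\le|z|$ and the two points are not independent. Therefore
$$|z-h|-(|z|-|h|)\le\int\delta r\,(d\ell-dy)\le\delta|z|.\tag{8}$$
So every $z\in Z$ has root distance at most $(1+\gamma+\delta)|z|$. By Lemma 6, every $p\in S$ has root distance at most $(1+2\gamma+\delta)|p|=(1+\varepsilon)|p|$.

### 5.4 Length

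Edges of the first kind cost $O(\eta w/\varepsilon)$ by (7). By (8), an edge of the second kind has length at most $(\alpha+\delta)|z|$. By Lemma 6, these edges also cost $O(\eta w/\varepsilon)$ in total.

It remains to bound the radial paths. For a cell $Q$, let $r_Q$ be its inner radius and $n_Q$ its number of hubs. For a cone $\Gamma$, put
$$\nu_\Gamma(t)=\max\{n_Q:\ Q\subset\Gamma,\ r_Q>t\}.$$
The $k$-th radial path of $\Gamma$ has length at most $(1+\gamma)e^\alpha\max\{r_Q:Q\subset\Gamma,\ n_Q\ge k\}$. So all radial paths together have length at most
$$(1+\gamma)e^\alpha A,\qquad\text{where }A=\sum_\Gamma\int_0^L\nu_\Gamma(t)\,dt.$$

View the forest $T\cap Q$ in the coordinates of $Q$. Let $\ell_Q$ be its length, $H_Q$ the measure of its set of heights, and $k_Q$ its number of components. Put $B_Q=\ell_Q-H_Q+8k_Q\ge0$. Corollary 9 gives $(1+\kappa)n_Q\le\kappa\varphi/\delta+B_Q$. Hence
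$$(1+\kappa)\nu_\Gamma(t)\le\frac{\kappa\varphi}\delta+\sum_{Q\subset\Gamma,\ r_Q>t}B_Q.$$
Integrate over $t\in[0,L]$ and sum over the $2\pi/\varphi$ cones. Since $2\pi\kappa=1$,
$$(1+\kappa)\,\delta A\le L+\sum_Q\delta r_Q\,(\ell_Q-H_Q+8k_Q).\tag{9}$$

We estimate the three sums in (9).

- The Euclidean length of $T\cap Q$ is at least $\delta r_Q\ell_Q$. Thus $\sum_Q\delta r_Q\ell_Q\le w$.
- The radii attained on $T\cap Q$ form a set of measure at most $e^\alpha\delta r_QH_Q$, and $T$ attains every radius in $(0,L]$. Thus $\sum_Q\delta r_QH_Q\ge e^{-\alpha}L$.
- The tree $T$ is connected and contains $s\notin Q$, so each component of $T\cap Q$ contains a point of $V$. Each point of $V$ lies in at most four cells. By (7), $\sum_Q\delta r_Qk_Q=O(\eta w)$.

So the right side of (9) is at most $w+(1-e^{-\alpha})L+O(\eta w)=(1+O(\eta))w$. The whole graph, including $T$, has length at most
$$\frac{1+O(\eta)}{1+\kappa}\cdot\frac w\varepsilon=\Big(\frac{2\pi}{2\pi+1}\cdot\frac1\varepsilon+O(\varepsilon^{-10/11})\Big)w.$$
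Its shortest-path tree proves Theorem 2. ∎
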